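# Compression to the Entropy with a Bounded Number of Bit Probes

Claude

*Autonomous unpublished manuscript*

**Abstract.** A source code is *locally decodable* if every source symbol can be read back from a bounded number of stored bits. Such codes are known at every rate above the entropy, but their number of probes grows as the rate approaches the entropy. The known proofs that it must grow fail for *dyadic* sources, whose probabilities are integer multiples of a power of $1/2$. We settle this case. A memoryless source can be compressed to its entropy with a bounded number of probes if and only if it is dyadic. For a nonuniform dyadic source, locality costs exactly $\frac12\log n+O(1)$ bits at block length $n$. The converse follows from shortening, and the matching construction is a concatenated code. We also store an arbitrary $n/4$-element subset of an $n$-element universe within $O(\sqrt{n\log n})$ bits of the minimum, answering membership queries with $O(1)$ nonadaptive bit probes.

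## I. Introduction

Large data sets are usually stored in compressed form and read in small pieces. A reader who wants one symbol should not have to decompress the whole file. This paper asks how much space is lost when the reader may inspect only a constant number of stored bits.

Without this constraint the answer is classical. Consider $n$ symbols of a memoryless source with entropy $H$ and information variance $V>0$. The least number of bits that represents them with error probability $\epsilon$ is [1], [2]

$$nH+\sqrt{nV}\,Q^{-1}(\epsilon)-\tfrac12\log n+O(1),\tag{1}$$

where $Q$ is the Gaussian tail function. Makhdoumi, Huang, Médard and Polyanskiy [3] reached the entropy with $O(\log n)$ probes per symbol. Mazumdar, Chandar and Wornell [4] reached rate $H+\eta$ with a number of probes that depends only on $\eta$; see [5], [6] for universal and updatable versions. They also showed that this number must grow as $\eta\to0$, by an argument that excludes dyadic sources.

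The same exception appears for succinct data structures [7], [8]. Viola [9] proved that storing the $n/3$-element subsets of $\{1,\dots,n\}$, with $r$ bit probes per membership query, takes at least

$$\log\binom{n}{n/3}+\frac{n}{2^{O(r)}}-\log n\tag{2}$$

bits. The proof uses the fact that a function of a few uniform bits cannot equal $1$ with probability $1/3$. For density $1/4$, the known lower bounds on the redundancy are only logarithmic [10], [11]. On the constructive side, the closest work is by Horacsek, Lee, Shinkar, Viola and Zhou [12]. They generate dyadic sources from $(H+\eta)n$ bits with a locality that depends on $\eta$. To our knowledge, every earlier construction for density $1/4$ with a bounded number of bit probes has redundancy linear in $n$, and it has been open whether this is necessary.

### A. Our Contribution

We show that it is not. For every dyadic source there is a fixed locality at which the optimal length is

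$$nH+\sqrt{nV}\,Q^{-1}(\epsilon)+O(1).$$

Every other source loses a linear number of bits at every fixed locality (Theorem 3). For dyadic sources we also give error-free codes with redundancy $O(\sqrt{n\log n})$ (Theorem 4). Hence the analogue of (2) for density $1/4$ is false.

Our converse resembles the method of Cadambe and Mazumdar [13] for locally recoverable codes. They use locality to select a set of coordinates, shorten the code on that set at a cost equal to the logarithm of the number of patterns, and apply a classical bound to what remains. In Section III we take similar steps with the codebook of a local decoder. Conditioning on frequently probed bits is also the method of [9]–[11]. The linear loss for nondyadic sources is essentially known from [4], [9], and our logarithmic bound parallels those of [10], [11] for constant-weight words.

The shortening bound shows that a decoder loses linearly many bits unless it reproduces almost all local statistics of the source exactly. Our main new result is a construction that does so and meets the bound. Like the achievability scheme of [13], it concatenates a random linear outer code with a small inner map. Combining sparse checks with sparse generators is an idea from the compound codes of [14], and hashing by local random maps on top of a good code is from [15]. In our construction the values of the checks themselves carry source data, so the checks cost no space.

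*Notation.* Logarithms are binary, $[n]=\{1,\dots,n\}$, and $|z|$ is the Hamming weight of $z$. Linear algebra is over $\mathbb F_2$. Implied constants may depend on the source and on other fixed parameters, but never on the lengths $n$ and $k$.

## II. System Model: Locally Decodable Source Codes

Let $P$ be a distribution of full support on a finite alphabet $\mathcal X$, and let $X\sim P^n$. The *information content* of a word $x$ is
$$\imath(x)=\sum_i\log\frac1{P(x_i)}.$$
For a single letter, its mean is $H$, its variance is $V$, and its smallest and largest values are $h_-$ and $h_+$.

The source is *dyadic* if all its probabilities are multiples of $2^{-\kappa}$ for some integer $\kappa$. A uniform source on $2^j$ letters needs no compression, and we exclude it throughout. Thus $h_->0$, and a dyadic source has $V>0$.

**Definition 1.** An $(n,k)$ *decoder* is a map $f:\{0,1\}^k\to\mathcal X^n$. It has *locality* $r$ if each output symbol depends on at most $r$ input bits. Its *codebook* is $\mathcal C=f(\{0,1\}^k)$, and its *error probability* is $1-P^n(\mathcal C)$. We write $k^*(n,\epsilon,r)$ for the least $k$ such that some decoder of locality $r$ has error probability at most $\epsilon$.

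The encoder stores any preimage of the source word. A decoder making $r$ adaptive probes has locality below $2^r$, so our converse covers adaptive decoders too.

When $V>0$, the Berry–Esseen theorem gives, uniformly in $t$,

$$\Pr[\imath(X)>t]=Q\Big(\frac{t-nH}{\sqrt{nV}}\Big)+O(n^{-1/2}).\tag{3}$$

In particular, $\imath(X)$ lies in any given unit interval with probability $O(n^{-1/2})$.

## III. Bound on the Size of a Locally Decodable Codebook

**Theorem 1.** For every $r$ there are constants $c,C>0$ with the following property. For every $(n,k)$ decoder of locality $r$, there is a set $\mathcal E\subseteq\mathcal X^n$ with $P^n(\mathcal E)\le2^{-cn}$ such that:

- (a) for every unit interval $J$, at most $C2^k/\sqrt n$ words $x\in\mathcal C\setminus\mathcal E$ have $\imath(x)\in J$;
- (b) if $P$ is not dyadic, then $|\mathcal C\setminus\mathcal E|\le2^{k-cn}$.

For $\mathcal I\subseteq[k]$ and $z\in\{0,1\}^{\mathcal I}$, the *shortened decoder* is obtained by fixing the bits in $\mathcal I$ to $z$. Let $P_z$ be its output distribution when the remaining bits are uniform. The first lemma selects $\mathcal I$, and the second bounds each shortened decoder. All lemmas are proved in the appendix.

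**Lemma 1.** For every $\eta>0$ and every decoder of locality $r$, there are an integer $1\le\Delta\le2^{\lceil2r/\eta\rceil}$ and a set $\mathcal I$ with $|\mathcal I|\le\eta n/\Delta$ such that every bit outside $\mathcal I$ is read by fewer than $\Delta$ outputs.

**Lemma 2.** There are $\theta,\delta>0$, depending only on $P$ and $r$, for which the following holds. Suppose that every bit outside $\mathcal I$ is read by fewer than $\Delta$ outputs, and put $t=\lceil\theta n/(2r\Delta)\rceil$. Then every $z$ satisfies at least one of these conditions:

- (i) some set $\mathcal E_z$ has $P^n(\mathcal E_z)\le e^{-\delta^2t/2}$ and $P_z(\mathcal X^n\setminus\mathcal E_z)\le e^{-\delta^2t/(4r\Delta)}$;
- (ii) $P_z(\imath\in J)\le C'/\sqrt n$ for every unit interval $J$, where $C'$ depends only on $P$, $r$ and $\Delta$.

If $P$ is not dyadic, then (i) always holds.

*Proof of Theorem 1.* Apply Lemma 1 with $\eta=\theta\delta^2/(8r)$. Then $\Delta$ is bounded, $t=\Theta(n)$, and $|\mathcal I|\le\delta^2t/4$. Let $\mathcal E$ be the union of the sets $\mathcal E_z$ over all $z$ satisfying (i). Shortening costs a factor equal to the number of patterns on $\mathcal I$, so
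$$P^n(\mathcal E)\le2^{|\mathcal I|}e^{-\delta^2t/2}\le e^{-\delta^2t/4}.$$
For any set $\mathcal D\subseteq\mathcal X^n$,
$$|\mathcal C\cap\mathcal D|\le|f^{-1}(\mathcal D)|\le2^k\max_zP_z(\mathcal D).$$
Apply Lemma 2 with $\mathcal D=\{x\notin\mathcal E:\imath(x)\in J\}$ for (a), and with $\mathcal D=\mathcal X^n\setminus\mathcal E$ for (b). ∎

## IV. Applications of Theorem 1

Fix $r$ and $0<\epsilon<1$, and let $n$ be large.

### Nondyadic sources

A word with $\imath(x)>k-cn/2$ has probability below $2^{-k+cn/2}$. Part (b) therefore gives
$$P^n(\mathcal C)\le\Pr[\imath(X)\le k-cn/2]+2^{-cn}+2^{-cn/2}.$$
By the law of large numbers,

$$k^*(n,\epsilon,r)\ge(H+c/3)n.\tag{4}$$

### Dyadic sources

Apply part (a) to the intervals $(k+j,k+j+1]$ for $j\ge0$. This gives
$$P^n(\mathcal C)\le\Pr[\imath(X)\le k]+2^{-cn}+\frac C{\sqrt n}\sum_{j\ge0}2^{-j}.$$
Combining this with (3),

$$k^*(n,\epsilon,r)\ge nH+\sqrt{nV}\,Q^{-1}(\epsilon)-O(1).\tag{5}$$

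### Sets of a given size

Let $P$ be Bernoulli$(p)$, with $p\ne1/2$ and $pn$ an integer. The words of weight $pn$ are equiprobable and have total probability $\Theta(n^{-1/2})$, so $\mathcal E$ contains a vanishing fraction of them. By part (a), a codebook containing a fraction $1-\epsilon$ of these words has

$$k\ge\log\binom n{pn}+\tfrac12\log n-O(1).\tag{6}$$

## V. Concatenated Codes and Tightness of Theorem 1

We now show that (5) and (6) are tight for dyadic sources. For use in Section VI we allow *partial words*, in which some positions are blank. A blank contributes nothing to $\imath$ and agrees with every letter.

**Theorem 2.** Let $P$ be dyadic and $0<\sigma<1$. There are constants $r,c>0$ such that, for all large $n$ and all integers $k\in[\sigma n,n/\sigma]$, there is a map $F(y,w)\in\mathcal X^n$ with the following properties.

1. The input $y$ has $k$ bits, the *seed* $w$ has $O(n)$ bits, and each output depends on at most $r$ bits of $(y,w)$.
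2. Let $x$ be a partial word with no blank in its first $\lfloor\sigma n\rfloor$ positions. For a uniform seed $W$, let $Z_x$ be the number of $y$ for which $F(y,W)$ agrees with $x$. Then, with $\mu=2^{k-\imath(x)}$,

$$\mathbb EZ_x=\mu,\qquad\operatorname{Var}Z_x\le\mu+2^{-cn}\mu^2.\tag{7}$$

In particular, by Chebyshev's inequality,

$$\Pr[Z_x=0]\le2^{\imath(x)-k}+2^{-cn}.\tag{8}$$

Besides inexact local statistics, there is a second source of loss. If a typical stored bit can be flipped without changing the output with some fixed positive probability, then a linear number of bits is wasted. We prevent this by forcing any two inputs with the same output to be far apart, using the following checks.

**Lemma 3.** For every $0<\xi\le1/2$ there are integers $a,d$ and a constant $\gamma>0$ such that, for all large $k$, there is a matrix $A$ with $k$ columns and these properties.

1. Its rows are linearly independent and have weight at most $d$.
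2. The rows form $N$ groups of size $a$, where $aN\le\xi k$.
3. If $0<|z|<\gamma k$, then some group of $Az$ contains at least two ones.

On vectors of large weight, sparse random rows can imitate fully random ones almost exactly.

**Lemma 4.** Fix $\gamma,\lambda>0$. There are constants $D,c'>0$ such that the following holds for all large $k$. Let $A$ have $k$ columns and $\rho\le k/2$ linearly independent rows, and let $b\le\lambda k$. There are vectors $g_{i,l}\in\mathbb F_2^k$ of weight at most $7$, for $i\in[b]$ and $0\le l\le D$, such that the matrix $B$ with rows
$$g_{i,0}+\sum_{l=1}^DW_{i,l}\,g_{i,l}\qquad(W_{i,l}\text{ independent uniform bits})$$
satisfies
$$\mathbb E\,\big|\{z\ne0:Az=\alpha,\ Bz=\beta\}\big|\le2^{k-\rho-b}\,(1+2^{-c'k}).$$
This holds for every $\beta$ and every $\alpha$ for which $Az=\alpha$ has no solution with $0<|z|<\gamma k$.

*Proof of Theorem 2.* Take $A$ from Lemma 3 with $\xi=\min\{1/2,\ \sigma^2/(1+1/h_-)\}$, and put $m=\lceil a/h_-\rceil$. Then
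$$Nm\le aN(1+1/h_-)\le\sigma n.$$
Let all probabilities of $P$ be multiples of $2^{-\kappa}$. Since $\kappa\ge h_-$, we have $\kappa m\ge a$.

*The inner map.* Divide $\{0,\dots,2^{\kappa m}-1\}$ into intervals, one for each $v\in\mathcal X^m$, of length $2^{\kappa m}P^m(v)$. These lengths are integers because $P$ is dyadic, and each is at most $2^{\kappa m-a}$.

List $\{0,1\}^a$ in Gray code order, so that consecutive strings differ in one bit. Call the first $a$ bits of a string in $\{0,1\}^{\kappa m}$ its *label*. If the label has position $j\in\{0,\dots,2^a-1\}$ in the list and the remaining bits represent the integer $j'$, identify the string with $j2^{\kappa m-a}+j'$. Let $\phi$ send the string to the word $v$ whose interval contains this integer.

The map $\phi$ sends the uniform distribution exactly to $P^m$. Each interval meets at most two labels, and these are consecutive in the list. Hence

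$$\phi(u)=\phi(u')\ \Longrightarrow\ \text{the labels of }u,u'\text{ differ in at most one bit.}\tag{9}$$

*The outer code.* Put $L=\kappa m\lceil n/m\rceil$, and regard $\mathbb F_2^L$ as $\lceil n/m\rceil$ blocks of $\kappa m$ bits. Define an $L\times k$ matrix $G$ as follows. The label rows of the first $N$ blocks are the $N$ groups of $A$. The other $b=L-aN$ rows are those of the matrix $B$ of Lemma 4, with $\lambda=2\kappa/\sigma$.

The seed consists of the bits $W_{i,l}$ and a mask $M\in\mathbb F_2^L$. To compute $F(y,W)$, apply $\phi$ to each block of $Gy+M$ and keep the first $n$ letters. Each bit of $Gy+M$ depends on a bounded number of bits of $(y,W)$, which proves property 1.

*The moments.* Let $\mathcal S\subseteq\mathbb F_2^L$ be the set of strings whose blockwise image agrees with $x$. Then $|\mathcal S|=2^{L-\imath(x)}$. Since $M$ is uniform, $\mathbb EZ_x=2^{k-L}|\mathcal S|=\mu$. Counting pairs $(y,y+z)$ in the same way gives
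$$\mathbb E[Z_x(Z_x-1)]=2^{k-L}\sum_{u,u'\in\mathcal S}\mathbb E\,\big|\{z\ne0:Gz=u+u'\}\big|.$$
Let $\alpha$ be the part of $u+u'$ on the rows of $A$. The first $N$ blocks of $x$ contain no blank, so by (9) every group of $\alpha$ has weight at most one. By Lemma 3, the equation $Az=\alpha$ has no solution with $0<|z|<\gamma k$. Lemma 4 therefore applies to every term, and
$$\mathbb E[Z_x(Z_x-1)]\le2^{2(k-L)}|\mathcal S|^2(1+2^{-c'k})=\mu^2(1+2^{-c'k}).$$
This proves (7) with $c=\sigma c'$. ∎

**Theorem 3.** If $P$ is dyadic, there is an $r_0$, depending only on $P$, such that for every fixed $r\ge r_0$ and $0<\epsilon<1$,
$$k^*(n,\epsilon,r)=nH+\sqrt{nV}\,Q^{-1}(\epsilon)+O(1).$$
If $P$ is not dyadic, then $k^*(n,\epsilon,r)\ge nH+\Omega(n)$ for every fixed $r$ and $0<\epsilon<1$. Consequently, rate $H+o(1)$ is achievable with vanishing error probability and bounded locality if and only if $P$ is dyadic.

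*Proof.* The lower bounds are (4) and (5). For the upper bound, apply Theorem 2 with any $\sigma$ satisfying $\sigma<H<1/\sigma$. By (8), some fixed seed gives a decoder with error probability at most
$$\Pr[\imath(X)>k]+\sum_{j\ge0}2^{-j}\Pr[k-j-1<\imath(X)\le k-j]+2^{-cn}.$$
By (3), this equals $Q\big((k-nH)/\sqrt{nV}\big)+O(n^{-1/2})$. It is at most $\epsilon$ once $k$ exceeds $nH+\sqrt{nV}Q^{-1}(\epsilon)$ by a large enough constant. The locality does not depend on $\epsilon$, so $\epsilon$ may also tend slowly to zero. ∎

Now let $p$ be dyadic. Every word of weight $pn$ has
$$\imath(x)=nH=\log\binom n{pn}+\tfrac12\log n+O(1).$$
Averaging (8) over these words with $k=\lceil nH+\log(2/\epsilon)\rceil$ shows that (6) is tight as well.

## VI. Constructions Without Error

A data structure has to represent every input. We achieve this by letting the encoder choose the seed and store it. To keep the seed short, we distribute the data among many smaller codes that share one seed.

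**Theorem 4.** For every dyadic $P$ there is a constant $r$ with the following property. For every $n\ge2$ and $t\ge0$, some decoder of locality $r$ with $k\le t+O(\sqrt{n\log n})$ has in its codebook every word $x$ with $\imath(x)\le t$.

In particular, for fixed dyadic $p$, all $pn$-element subsets of $[n]$ can be stored in $\log\binom n{pn}+O(\sqrt{n\log n})$ bits with $O(1)$ nonadaptive bit probes per membership query.

The smaller codes must receive almost equal amounts of information, whatever $x$ is. An expander makes this possible.

**Lemma 5.** For every $\Lambda\ge1$ there is an integer $e_0$ with the following property. For every large power of two $K$, there is an $e_0$-regular bipartite graph with $K$ vertices on each side such that any supplies on the left and demands on the right, all in $[1,\Lambda]$ and with equal totals, are met exactly by a nonnegative flow on the edges.

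*Proof of Theorem 4.* We may assume that $n$ is large and $nh_-\le t\le nh_+$. Put $\tau=h_+/h_-$. Choose a power of two $K=\Theta(\sqrt{n/\log n})$, and cut $x$ into $K$ segments of length $\ell=\lfloor n/K\rfloor$. Fewer than $K$ letters remain, and we store them uncompressed. The *head* of a segment is its first $\lfloor\ell/(2\tau)\rfloor$ letters, and the rest is its *tail*.

*Balancing.* Let $\bar\imath\le t/K$ be the average information content of a segment. There are $K$ bins, and bin $j$ receives head $j$. Give segment $j$ the supply $\imath(\text{tail}_j)$, and give bin $j$ the demand $\bar\imath-\imath(\text{head}_j)$. The totals agree, and all these numbers lie in $[\ell h_-/2,\ \ell h_+]$. After rescaling, Lemma 5 with $\Lambda=2\tau$ provides a flow on a graph that does not depend on $x$. We call the flow on an edge its *quota*.

*Rounding.* Put $R=\lceil2e_0\tau\rceil$. Cut each tail into chunks, taking $\lceil s/R\rceil$ letters whenever $s$ letters remain. This produces $O(\log n)$ chunks, in positions independent of $x$. Send each chunk in turn along the edge with the largest unspent quota, and subtract its information content from that quota.

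When $s$ letters remain, the unspent quotas sum to at least $sh_-$, so the largest is at least $sh_-/e_0$. If $s\ge R$, the next chunk has information content at most $2sh_+/R\le sh_-/e_0$, and it fits. Only the last letters, fewer than $R$ of them, can overdraw a quota. Each bin therefore receives information content at most $t/K+e_0Rh_+$.

*Encoding.* For bin $j$, form a partial word from head $j$ followed by the $e_0$ adjacent tails, leaving blank the chunks sent elsewhere. These words have a common length $n_0=\Theta(\ell)$. Give each bin
$$k_0=\lceil t/K+e_0Rh_++\log K\rceil+1=\Theta(\ell)$$
bits. Theorem 2 applies to $(n_0,k_0)$ with a $\sigma$ depending only on $P$. By (8), a uniform seed fails for a given bin with probability at most $1/(2K)+2^{-cn_0}$. Hence some seed works for all $K$ bins.

Store this seed, one solution $y$ for each bin, and for each chunk the edge along which it was sent. The total length is
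$$Kk_0+O(\ell)+O(K\log n)=t+O(\sqrt{n\log n}).$$

*Decoding.* A letter of a head is one output of $F$ in its own bin. A letter of a tail is determined by the $O(1)$ bits naming its chunk's edge, together with one output of $F$ in each of the $e_0$ adjacent bins. Each such output reads $O(1)$ bits of the bin and of the stored seed, at fixed addresses. ∎

## VII. Discussions

### A. Sampling

The decoder of Theorem 2 also generates the source from nearly the minimum number of random bits. Put $s=h_+\sqrt{n\ln n}$ and $k=\lceil nH+2s\rceil$, and let $Y$ be uniform on $\{0,1\}^k$. By (7), the total variation distance between the law of $F(Y,w)$ and $P^n$, averaged over the seed $w$, is
$$\sum_xP^n(x)\,\mathbb E\Big(1-\frac{Z_x}{\mathbb EZ_x}\Big)^{+}\le\Pr[\imath(X)>nH+s]+\sqrt{2^{-s}+2^{-cn}}.$$
By Hoeffding's inequality this is at most $1/n$ for large $n$. Thus a dyadic source can be sampled within distance $1/n$, with bounded locality, from $nH+O(\sqrt{n\log n})$ bits. This replaces the linear excess in [12] by a sublinear one.

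### B. Remaining questions

For error-free storage of all sets of a dyadic density $p\ne1/2$, we have only placed the optimal redundancy between $\frac12\log n-O(1)$ and $O(\sqrt{n\log n})$. Our encoders use exhaustive search, and our locality constants are large. We do not know whether the same lengths can be reached with efficient encoding, or what the least sufficient locality is for Bernoulli$(1/4)$.

## Appendix

### A. Proof of Lemma 1

Let $\mathcal I_j$ be the set of bits read by at least $2^j$ outputs. A bit read by $s$ outputs contributes at most $2s$ to $\sum_{j\ge0}2^j|\mathcal I_j|$, so this sum is at most $2rn$. Hence $2^j|\mathcal I_j|\le\eta n$ for some $j\le\lceil2r/\eta\rceil$. Take $\Delta=2^j$ and $\mathcal I=\mathcal I_j$. ∎

### B. Proof of Lemma 2

Call two outputs *adjacent* if they read a common bit outside $\mathcal I$. A *defect* is a set $\mathcal G$, consisting of one output or of two adjacent outputs, on which the marginal of $P_z$ differs from $P^{|\mathcal G|}$. Each output belongs to at most $1+r(\Delta-1)\le r\Delta$ defects.

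The probabilities of such a marginal are multiples of $4^{-r}$, so only finitely many marginals can occur. There is therefore a $\delta=\delta(P,r)>0$ such that every defect has a pattern whose probability under $P_z$ exceeds its probability under $P^n$ by at least $\delta$.

Set $\theta=V/(2V+4h_+^2)$ if $P$ is dyadic, and $\theta=1$ otherwise.

*Case 1: there are at least $\theta n$ defects.* This always happens when $P$ is not dyadic, since every single output is then a defect. Greedily choose $t$ pairwise disjoint defects, and fix a pattern as above for each. Let $T(x)$ be the number of these patterns that occur in $x$, and put
$$\mathcal E_z=\{x:T(x)\ge\mathbb E_{P^n}T+\delta t/2\}.$$
Under $P^n$ the $t$ indicators are independent, so Hoeffding's inequality gives $P^n(\mathcal E_z)\le e^{-\delta^2t/2}$.

Under $P_z$ the mean of $T$ is larger by at least $\delta t$. Let $c_j\le\Delta$ be the number of chosen defects that read the free bit $j$. Flipping this bit changes $T$ by at most $c_j$, and $\sum_jc_j^2\le2r\Delta t$. McDiarmid's inequality gives $P_z(\mathcal X^n\setminus\mathcal E_z)\le e^{-\delta^2t/(4r\Delta)}$. This is (i).

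*Case 2: there are fewer than $\theta n$ defects.* Expand the variance of $\imath$ under $P_z$. An output that is not a defect contributes $V$. A pair that is not a defect is independent and contributes nothing. A defective pair contributes at least $-2h_+^2$. The variance is therefore at least
$$nV-\theta n(V+2h_+^2)=nV/2.$$

We use the following form of [16, Theorem 2.7]. Suppose that $n$ random variables, each within $h$ of its mean, have a dependency graph of bounded degree, and that their sum has variance $s^2$. Then the distribution function of the normalized sum is within $O(nh^3/s^3)$ of the standard normal one, with a constant depending only on the degree.

Here adjacency is a dependency graph, because two sets of outputs with no adjacent pair between them read disjoint free bits. Its degree is below $r\Delta$. Each unit interval thus has probability $O(n^{-1/2})$, which is (ii). ∎

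### C. Proof of Lemma 3

*Graphs.* Let $d\ge4$ be a power of two. Start with two vertices joined by $d$ parallel edges, colored by the elements of $\mathbb F_2^{\log d}$. Repeated 2-lifts turn this graph into $K_{d,d}$: at stage $j$, each side is $\mathbb F_2^j$, and an edge of color $c$ joins the left vertex $p$ to the right vertex $p+(c_1,\dots,c_j)$.

The graph $K_{d,d}$ is Ramanujan, and by [17] every regular bipartite Ramanujan graph has a Ramanujan 2-lift. Continuing, we obtain for every power of two $v\ge d$ a $d$-regular bipartite graph with $v$ vertices on each side and nontrivial eigenvalues at most $2\sqrt d$ in absolute value. Every vertex sees each color once. The expander mixing lemma states that sets of $sv$ left vertices and $s'v$ right vertices span $E$ edges, where

$$|E-dvss'|\le2v\sqrt{d\,ss'(1-s)(1-s')}.\tag{10}$$

*The matrix.* Let $d$ be a large power of $16$ with $4d^{-1/4}\le\xi$, and put $a=d^{3/4}$. Choose $a\times d$ matrices $A_L,A_R$ whose $2a$ rows are linearly independent and which satisfy
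$$|A_L\zeta|\ge2\quad\text{and}\quad|A_R\zeta|\ge2\qquad\text{whenever }0<|\zeta|<4\sqrt d.$$
Uniformly random matrices fail with probability at most $2^{2a-d}+2(d+1)^{4\sqrt d}(a+1)2^{-a}$, which is below $1$ for large $d$.

Let $v$ be the least power of two with $dv\ge k$. As in an expander code [18], index the columns by the edges of the graph. Each left vertex contributes a group of $a$ rows, which applies $A_L$ to its edges in color order. Each right vertex does the same with $A_R$. The rows have weight at most $d$, and their number is $2av<4kd^{-1/4}\le\xi k$.

*Rank.* For the two-vertex graph the rows are independent by construction. A 2-lift replaces the current matrix by
$$\begin{pmatrix}A_0&A_1\\A_1&A_0\end{pmatrix},$$
where $A_0+A_1$ is the current matrix. Suppose that $(u_0,u_1)$ lies in the left kernel. Adding the two resulting equations gives $(u_0+u_1)(A_0+A_1)=0$, so $u_0=u_1$. Either equation then reads $u_0(A_0+A_1)=0$, so $u_0=u_1=0$. Independence therefore survives every lift.

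*Weight.* Suppose that $z\ne0$ and every group of $Az$ has weight at most one. View $z$ as a set of edges. Every vertex it touches meets at least $4\sqrt d$ of its edges. If it touches $sv$ left vertices and $s'v$ right vertices, then (10) gives
$$4v\sqrt{d\,ss'}\le|z|\le dvss'+2v\sqrt{d\,ss'}.$$
Hence $\sqrt{ss'}\ge2/\sqrt d$ and $|z|\ge8v\ge8k/d$. Take $\gamma=8/d$.

Finally, shorten to length $k$ by keeping $k$ columns that include a basis of the column space. This preserves all three properties. ∎

### D. Proof of Lemma 4

Let $\mathcal F\subseteq[k]$ be the complement of a set of $\rho$ independent columns of $A$. Then $|\mathcal F|\ge k/2$, and no nonzero vector in the row space of $A$ is supported inside $\mathcal F$.

Draw the $g_{i,l}$ independently. Each is the sum of six independent uniform unit vectors supported in $\mathcal F$ and an independent seventh vector. The seventh is zero with probability $1/2$, and otherwise is a uniform unit vector of $\mathbb F_2^k$. Call $i$ *silent* for $z$ if $g_{i,l}\cdot z=0$ for all $1\le l\le D$. Put
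$$j_0=\lfloor kD^{-2/3}\rfloor,\qquad j_1=\Big\lceil\frac{2(1+\lambda)k}{\gamma D}\Big\rceil.$$
We first show that, for large $D$, the vectors can be fixed so that both of the following hold.

- **(P1)** Any $j_0$ or fewer of them are linearly independent modulo the row space of $A$.
- **(P2)** Every $z$ with $|z|\ge\gamma k$ has fewer than $j_1$ silent indices.

*Property (P1).* By Fourier inversion, a sum of $2s$ uniform unit vectors in $\mathbb F_2^{\mathcal F}$ takes any given value with probability at most the $2s$-th moment of an average of $|\mathcal F|$ independent signs. This moment is at most $(2s/|\mathcal F|)^s$.

Consider the sum of $j$ specified vectors $g_{i,l}$, and condition on their seventh summands. At most one value of the sum of the other $6j$ summands puts the total in the row space of $A$. So this event has probability at most $(12j/k)^{3j}$. There are at most $2D\lambda k$ vectors in all, and hence (P1) fails with probability at most
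$$\sum_{j=1}^{j_0}\Big(\frac{2eD\lambda k}{j}\Big)^j\Big(\frac{12j}k\Big)^{3j}\le\sum_{j\ge1}\big(2e\cdot12^3\lambda D^{-1/3}\big)^j\le\frac13.$$

*Property (P2).* If $|z|\ge\gamma k$, the seventh summand has inner product $1$ with $z$ with probability between $\gamma/2$ and $1/2$. Thus $\Pr[g_{i,l}\cdot z=0]\le1-\gamma/2$. A union bound over $z$ and over sets of $j_1$ indices shows that (P2) fails with probability at most
$$2^{k+b}e^{-\gamma Dj_1/2}\le(2/e)^{(1+\lambda)k}=o(1).$$

*The count.* Fix vectors satisfying (P1) and (P2). The bits $(Bz)_i$ are independent. Such a bit equals $g_{i,0}\cdot z$ if $i$ is silent, and is uniform otherwise. Therefore
$$2^b\Pr[Bz=\beta]=\sum_{\mathcal T\subseteq[b]}\psi_{\mathcal T}(z),\qquad\psi_{\mathcal T}(z)=\prod_{i\in\mathcal T}\mathbf 1[i\text{ is silent for }z]\,(-1)^{g_{i,0}\cdot z+\beta_i}.$$
Let $\mathcal Z=\{z:Az=\alpha\}$, which has $2^{k-\rho}$ elements, and let $\nu$ be the number of sets $\mathcal T$ with $|\mathcal T|<j_1$. By (P2) and the assumption on $\alpha$, only these sets contribute for nonzero $z\in\mathcal Z$. Including $z=0$ in the truncated sum changes it by at most $\nu$. Hence

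$$2^b\,\mathbb E\,\big|\{z\in\mathcal Z\setminus\{0\}:Bz=\beta\}\big|\le\nu+\sum_{|\mathcal T|<j_1}\ \sum_{z\in\mathcal Z}\psi_{\mathcal T}(z).\tag{11}$$

Put $j_2=\lfloor j_0/(D+1)\rfloor$. By (P1), the forms $g_{i,l}\cdot z$ belonging to any $j_2$ or fewer indices $i$ are jointly uniform on $\mathcal Z$. So the average of $\psi_{\mathcal T}$ over $\mathcal Z$ is

- $1$ if $\mathcal T$ is empty;
- exactly $0$ if $1\le|\mathcal T|\le j_2$;
- at most $2^{-Dj_2}$ in absolute value if $|\mathcal T|>j_2$, since $j_2$ specified indices must then be silent.

The right side of (11) is thus at most $2^{k-\rho}\big(1+\nu2^{-Dj_2}+\nu2^{-k/2}\big)$.

For large $k$ we have $Dj_2\ge kD^{-2/3}/2$. Also
$$\log\nu\le j_1\log(e\lambda k/j_1)=O(kD^{-1}\log D),$$
with a constant depending only on $\gamma$ and $\lambda$. Choose $D$ so large that $\log\nu\le kD^{-2/3}/4$. Both error terms are then at most $2^{-kD^{-2/3}/4}$, and the lemma follows with $c'=D^{-2/3}/5$. ∎

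### E. Proof of Lemma 5

Use the graph from Appendix C with $v=K$ and with degree a power of two $e_0\ge4\Lambda(\Lambda+1)$. Let $\mathcal T$ be a set of $sK$ left vertices and $\mathcal U$ a set of $s'K$ right vertices, with no edge between them. By the max-flow min-cut theorem, it suffices to show that the supply of $\mathcal T$ is at most the demand outside $\mathcal U$.

Since the totals agree, this is equivalent to the demand of $\mathcal U$ being at most the supply outside $\mathcal T$. By symmetry we may assume $s\le s'$, and it is then enough to prove $\Lambda s\le1-s'$.

This is immediate if $s'\le1/(\Lambda+1)$. Otherwise, (10) with $E=0$ gives $ss'\le4(1-s')/e_0$, and so
$$\Lambda s\le\frac{4\Lambda(\Lambda+1)}{e_0}\,(1-s')\le1-s'.\qquad∎$$
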